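\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}

\title{The Mean-Square Rate of Gaussian Coupling for Multivariate Empirical Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how closely the empirical process of $n$ uniform observations in $[0,1]^d$ can be coupled with its Gaussian limit. For every $d\ge3$, we show that the smallest root-mean-square error in the Cram\'er--von Mises norm is $n^{-1/2}(\log n)^{d-3/2}$, up to a factor $\log\log n$. The construction expands the process in products of binary digits and adds Gaussian noise to the coefficients on a schedule that depends on their depth. An exact equation expresses the cost of each step through the exponential of a Gaussian field. It remains effective for about $n\log n$ coefficients, which is more than the number of observations. A counting argument shows that no coupling can reach further. The lower bound also holds in the supremum norm, so no single power of $\log n$ extends the Koml\'os--Major--Tusn\'ady theorem to all dimensions.
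\end{abstract}

\noindent\textbf{\textit{Keywords---}} Empirical Process; Strong Approximation; Binary Expansion; Wasserstein Distance; Score Function; Brownian Sheet

\section{Introduction}\label{sec:intro}

Many nonparametric procedures are calibrated by replacing an empirical process with its Gaussian limit. A coupling of the two processes justifies this replacement for a whole class of statistics at once, and the size of the coupling error measures what is lost. The best possible error is well understood for univariate data. For multivariate data it has been an open question since the 1970s.

Let $X_1,\ldots,X_n$ be independent and uniform on $[0,1]^d$. The empirical process is
\[
\alpha_n(t)=n^{-1/2}\sum_{i=1}^n\big\{\mathbf 1(X_i\le t)-t_1\cdots t_d\big\},\qquad t\in[0,1]^d .
\]
Its limit is the pinned Brownian sheet $B$, the centered Gaussian process with the same covariance. We consider the optimal coupling error in the norm of the Cram\'er--von Mises statistic,
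\begin{equation}\label{eq:delta}
\Delta_n=\inf\Big\{\E\int_{[0,1]^d}|\alpha_n(t)-B(t)|^2\,dt\Big\}^{1/2},
\end{equation}
where the infimum is over all joint distributions of $\alpha_n$ and $B$. By the probability integral transform, this setting covers every distribution with independent continuous coordinates.

Existing couplings come from two main approaches. Dyadic quantile constructions bound the error in the supremum norm. They give $n^{-1/2}\log n$ for $d=1$ \citep{kmt} and $n^{-1/2}\log^2n$ for $d=2$ \citep{tusnady}. For $d\ge3$, following \citet{cr}, they give $n^{-1/(2d)}$ up to logarithms \citep{massart,rio94}; see \citet{cy} for recent extensions. \citet{rio96} obtained $n^{-1/12}$ up to logarithms in every dimension. The lower bound of \citet{beck} shows that $n^{-1/(2d)}$ is the right power for Euclidean balls, but it does not apply to distribution functions. The second approach consists of central limit theorems in Wasserstein distance \citep{zhai,emz,bonis}. For bounded vectors in dimension $N$, the first two of these papers give an error of order $(N/n)^{1/2}$ up to logarithms. Applied to a truncation of $\alpha_n$, this bounds $\Delta_n$ by $n^{-1/4}$ up to logarithms. To our knowledge, the exact logarithmic exponent of $\Delta_n$ has not been determined for any $d\ge3$. The following theorem determines it.

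\begin{theorem}\label{thm:main}
For every $d\ge3$ there are constants $c,C>0$ such that, for all sufficiently large $n$,
\[
c\,\frac{(\log n)^{d-3/2}}{\sqrt n}\ \le\ \Delta_n\ \le\ C\,\frac{(\log n)^{d-3/2}\log\log n}{\sqrt n}.
\]
\end{theorem}

\subsection{Our Contributions}

The exponent has a simple interpretation. Approximating the Brownian sheet by its leading $N$ coefficients leaves an error of order $N^{-1/2}(\log N)^{d-1}$. One might expect $n$ observations to imitate about $n$ Gaussian coefficients, which would give the exponent $d-1$. However, each observation carries about $\log n$ useful binary digits. The right value is $N\approx n\log n$, and this gives $d-3/2$. We make this precise through three contributions.

{\it 1. A score equation that works beyond the sample size.} In Section~\ref{sec:score}, we add Gaussian noise to the Walsh coefficients of the sample and compare the score of the result with the Gaussian score. The difference is controlled by the exponential of a Gaussian field. The resulting bound allows the noise to be so weak that a single observation has squared signal-to-noise ratio of order $\log n$.

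{\it 2. A limit on all couplings.} In Section~\ref{sec:lower}, we show that every coupling has error at least $cn^{-1/2}(\log n)^{d-3/2}$, except with probability $e^{-n}$.

{\it 3. A coupling that attains the exponent.} In Section~\ref{sec:coupling}, we construct the coupling in three steps. The main difficulty is that the sample is discrete, while smoothing it at all $\log n$ depths would cost too much. We pay for smoothing at only $O(\log\log n)$ depths, and handle the others by two entropy arguments.

Section~\ref{sec:disc} discusses what remains open. All proofs are given in the Supplementary Materials at the end of the paper. Throughout, $d\ge3$ is fixed, $n$ is large, $L=\log_2n$, and $c,C$ denote positive constants depending only on $d$. Entropies use natural logarithms.

\section{The Score Equation}\label{sec:score}

\subsection{Walsh Coefficients and Their Layers}

We use the multivariate Walsh system \citep{walsh,dp}. Write $x_i=\sum_{k\ge1}x_{i,k}2^{-k}$ with $x_{i,k}\in\{0,1\}$, and let $\oplus$ denote digitwise addition modulo two. An index $a=(a_1,\ldots,a_d)$ consists of $d$ finite sets of positive integers. Define
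\[
w_a(x)=\prod_{i=1}^d\prod_{k\in a_i}(-1)^{x_{i,k}},\qquad |a|=\sum_{i=1}^d\max a_i,
\]
with $\max\emptyset=0$. These functions form an orthonormal basis of $L^2[0,1]^d$, and $w_a(x\oplus y)=w_a(x)w_a(y)$ almost everywhere. We call $\{a:|a|=m\}$ the $m$th \emph{layer}. It has at most $2^m(m+1)^{d-1}$ elements. All vectors below are indexed by layers $m\ge1$.

Let $S_a=\sum_{i\le n}w_a(X_i)$, and let $Z=(Z_a)$ be an independent array of independent standard normal variables. We write $S_{\le m}$ for the restriction of $S$ to the first $m$ layers. For a random vector $V$, put
\[
[V]_m^2=4^{-m}\sum_{|a|=m}\E V_a^2,\qquad
\cW(V,V')^2=\inf\sum_m[V-V']_m^2,
\]
where the infimum is over couplings. Thus $\cW$ is a quadratic Wasserstein distance and satisfies the triangle inequality.

\begin{lemma}\label{lem:reduce}
We have $\sqrt n\,\Delta_n\le\cW(S,\sqrt nZ)$.
\end{lemma}

\subsection{The Equation and Its Consequences}

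Fix an interval $\cI\subset[1,L]$ of layers and a \emph{noise profile} $(\tau_m)_{m\in\cI}$ of positive numbers. For $|a|=m\in\cI$, set
\[
s_m=n2^{-m},\qquad\sigma_a^2=2^m\tau_m,\qquad Y_a=S_a+\sigma_aZ_a,\qquad
\tilde Y_a=\Big(\frac{n}{n+\sigma_a^2}\Big)^{1/2}Y_a .
\]
The signal-to-noise ratio in layer $m$ is $s_m/\tau_m$. As the noise grows, $\tilde Y$ moves from $S$ to $\sqrt nZ$. Let $\rho$ be the gradient of the log density of $Y$, evaluated at $Y$, and define
\begin{equation}\label{eq:r}
r_a=Y_a+(n+\sigma_a^2)\rho_a .
\end{equation}
This remainder would vanish if $S$ were Gaussian.

To describe $r$, let $\zeta_a=Z_a/\sigma_a$, and introduce a Gaussian field, its covariance kernel and its variance:
\[
G(x)=\sum_{|a|\in\cI}\zeta_aw_a(x),\qquad K(x)=\sum_{|a|\in\cI}\sigma_a^{-2}w_a(x),\qquad\ell=K(0).
\]
Thus $\E G(x)G(y)=K(x\oplus y)$. With colons denoting Wick products \citep{janson}, define
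\begin{gather*}
P_{a,q}=\frac1{q!}\int w_a(x)\,\wick{G(x)^q}\,dx,\qquad
Q_{a,q}=\frac1{(q-1)!}\int\wick{\zeta_aG(x)^{q-1}}\,dx,\\
F_a=\sum_{i=1}^nw_a(X_i)G(X_i)-n\zeta_a .
\end{gather*}
Finally, let $\phi(x)=(w_a(x))_{|a|\in\cI}$ and $Y^-=Y-\phi(X_n)$.

\begin{theorem}[Score Equation]\label{thm:equation}
For every real $\beta$ and every smooth, compactly supported $f$,
\begin{equation}\label{eq:score}
\E\big[(r_a-\beta F_a)f(Y)\big]
=n\,\E\Big[f(Y^-)\sum_{q\ge2}\big\{(1-\beta q)P_{a,q}-(1-\beta)Q_{a,q}\big\}\Big].
\end{equation}
Moreover, $Q_{a,2}=0$.
\end{theorem}

Two choices of $\beta$ are useful. With $\beta=0$, the fluctuation $F_a$ of the sample is absent. With $\beta=1/2$, the quadratic term cancels. To state the resulting bounds, put
\[
\eta=\sum_{j\in\cI}\frac1{\tau_j},\qquad
\kappa_m=\sum_{j\in\cI,\ j\le m}\frac{(m-j+1)^{d-1}}{\tau_j},\qquad c_0=\frac{4^{-d}}{100}.
\]
Note that $\ell\le(L+1)^{d-1}\eta$.

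\begin{theorem}\label{thm:bound}
Suppose that $\tau_j\ge2^{-(j-m)/4}\tau_m$ for all $j\ge m$ in $\cI$, and that one of the following holds:
\begin{enumerate}
\item[(a)] $\eta\le(L+1)^{1-d}$;
\item[(b)] $\eta\le c_0L^{2-d}$ and $\cI\subset[L-L^{1/4},L]$.
\end{enumerate}
Then for every $m\in\cI$,
\[
[r]_m\le C\,L^{(d-1)/2}\,s_m\min\Big\{\kappa_m,\ \kappa_m^{3/2}+(\ell/s_m)^{1/2}\Big\}.
\]
\end{theorem}

Under (a), we have $\ell\le1$, so each observation is hidden by the noise. Under (b), the noise may be smaller by a factor of order $L$. This factor accounts for the exponent $d-3/2$. The proof is a second moment calculation of the kind used for Gaussian multiplicative chaos \citep{kahane}. A similar gain, of logarithmically many coordinates per summand, occurs in compression by sparse linear regression \citep{vjt}.

\section{A Limit on All Couplings}\label{sec:lower}

Up to a negligible rounding error, $\alpha_n$ takes only $e^{Cn\log n}$ values. Small neighborhoods of so few functions cannot capture much of the law of $B$. This is the volume argument familiar from the quantization of Gaussian processes \citep{lp}.

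\begin{theorem}\label{thm:lower}
For every coupling of $\alpha_n$ and $B$,
\[
\Pb\big(\|\alpha_n-B\|_{L^2}\le c\,n^{-1/2}L^{d-3/2}\big)\le e^{-n}.
\]
\end{theorem}

Theorem~\ref{thm:lower} gives the lower bound in Theorem~\ref{thm:main}. It applies equally to the supremum norm, which dominates the $L^2$ norm.

\section{The Coupling and Its Properties}\label{sec:coupling}

\subsection{Transport by Added Noise}

Increasing the noise changes the law of $Y$ by a heat equation, which can be realized by a flow along the score. This device is due to \citet{ov}, and was applied to central limit theorems by \citet{lnp} and \citet{bonis}. We need a version that treats each layer separately.

\begin{lemma}\label{lem:flow}
Let $V$ be a bounded random vector indexed by the layers in $\cI$. Let $D$ take finitely many values, and let $(V,D)$ be independent of $Z$. Let each $\tau_m(u)$ be positive, nondecreasing, continuous and piecewise smooth on $[u_0,u_1]$. Define $Y(u)$, $\tilde Y(u)$, $\rho$ and $r$ as above, with $V$ in place of $S$ and with the conditional density given $D$. Then there is a coupling of $(D,Y(u_0))$ and $(D,Y(u_1))$ that keeps $D$ fixed and satisfies, for every $m\in\cI$,
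\begin{align}
[Y(u_1)-Y(u_0)]_m&\le\frac12\int2^m[\rho]_m\,d\tau_m,\label{eq:flow1}\\
[\tilde Y(u_1)-\tilde Y(u_0)]_m&\le\frac12\int\frac{s_m^{1/2}}{(s_m+\tau_m)^{3/2}}\,[r]_m\,d\tau_m.\label{eq:flow2}
\end{align}
\end{lemma}

\subsection{The Fine Layers}

We separate coarse and fine layers at
\[
m_*=\lfloor L-5d\log_2L\rfloor .
\]
The first step replaces the fine layers by normal variables that are independent of the coarse layers.

\begin{proposition}\label{prop:fine}
We have $\cW\big(S,(S_{\le m_*},\sqrt nZ_{>m_*})\big)\le CL^{d-3/2}\log L$.
\end{proposition}

Theorem~\ref{thm:bound} does not allow us to condition on noiseless coefficients. However, the layers far below $m$ have much less entropy than layer $m$ has coordinates, so they have little effect on its score. We therefore let the noise rise slowly across $O(\log L)$ layers, and apply Theorem~\ref{thm:bound} without the distant layers.

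\subsection{The Coarse Layers}

The vector $S_{\le m_*}$ lies in a translate of a lattice. Let $Y^0$ be its smoothed version with $\cI=[1,m_*]$ and the constant profile $\tau_m=T=(L+1)^d$. Simply adding this noise would cost about $L^d$. The second step does better, because the law of $S_{\le m_*}$ is already nearly invariant under a short basis of the lattice.

\begin{proposition}\label{prop:lattice}
We have $\cW(S_{\le m_*},\tilde Y^0)\le CL^{d/2}$.
\end{proposition}

The third step sends the noise to infinity, with finer layers losing their signal first. Each layer uses the bound from $\beta=1/2$ while its signal is strong, and the bound from $\beta=0$ afterwards.

\begin{proposition}\label{prop:coarse}
We have $\cW(\tilde Y^0,\sqrt nZ_{\le m_*})\le CL^{d/2}\log L$.
\end{proposition}

Since $d/2\le d-3/2$ for $d\ge3$, the three propositions and the triangle inequality give $\cW(S,\sqrt nZ)\le CL^{d-3/2}\log L$. With Lemma~\ref{lem:reduce}, this proves the upper bound in Theorem~\ref{thm:main}.

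\section{Summary and Discussions}\label{sec:disc}

We have shown that $\sqrt n\,\Delta_n=(\log n)^{d-3/2+o(1)}$ in every dimension $d\ge3$. A single coupling therefore approximates every statistic that is Lipschitz in the Cram\'er--von Mises norm, at the parametric rate up to this logarithmic factor.

Two questions are not settled here. The first is whether the factor $\log\log n$ can be removed. It comes from the initial noise in Proposition~\ref{prop:fine} and, for $d=3$, also from Proposition~\ref{prop:coarse}. The second is the exact exponent in the supremum norm, for which we prove only the lower bound $d-3/2$. Our entropy arguments control the error on average over $t$, and they do not exclude larger errors at rare locations.

\appendix
\section*{Supplementary Materials}

\section{Proofs for Section~\ref{sec:score}}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
Let $J_a(t)=\int_{[0,t]}w_a$. A univariate Walsh function whose last digit is $k\ge1$ has integral zero over every dyadic interval of length $2^{1-k}$. Hence $|J_a|\le2^{-|a|}$. Expanding $\mathbf 1(x\le t)$ in the Walsh basis gives
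\[
\sqrt n\,\alpha_n=\sum_{|a|\ge1}S_aJ_a,\qquad B\overset{\rm law}{=}\sum_{|a|\ge1}Z_aJ_a,
\]
with convergence in mean square.

Given any coupling of $S$ and $Z$, multiply both $S_a$ and $Z_a$ by $w_a(\xi)$, where $\xi$ is an independent uniform point. This is the random digital shift of quasi-Monte Carlo theory \citep{dp}. It preserves both marginal laws, since the points $X_i\oplus\xi$ are again independent and uniform. It also makes the differences $S_a-\sqrt nZ_a$ mutually orthogonal. For the new coupling,
\[
n\,\E\|\alpha_n-B\|_{L^2}^2=\sum_a\E(S_a-\sqrt nZ_a)^2\|J_a\|_{L^2}^2\le\sum_m[S-\sqrt nZ]_m^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equation}]
Since $\rho_a=-\E[\zeta_a\mid Y]$, we have $r_a=\E[S_a\mid Y]+n\rho_a$. Therefore
\[
\E[r_af(Y)]=\E[S_af(Y)]-n\,\E\,\partial_af(Y).
\]
For a fixed vector $v$, a shift of the normal variables gives
\[
\E f(Y^-+v)=\E\Big[f(Y^-)\sum_{q\ge0}\frac{\wick{\langle v,\zeta\rangle^q}}{q!}\Big].
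\]
We use this identity and its derivatives in $v$ at $v=\phi(x)$, where $\langle v,\zeta\rangle=G(x)$. Integrating over $X_n=x$ and using exchangeability, we obtain
\begin{align*}
\E[S_af(Y)]&=n\,\E\Big[f(Y^-)\sum_{q\ge1}P_{a,q}\Big],\\
\E[\zeta_af(Y)]=\E\,\partial_af(Y)&=\E\Big[f(Y^-)\sum_{q\ge1}Q_{a,q}\Big],\\
\E[w_a(X_n)G(X_n)f(Y)]=\E[w_a(X_n)\partial_{\phi(X_n)}f(Y)]&=\E\Big[f(Y^-)\sum_{q\ge1}qP_{a,q}\Big].
\end{align*}
The first line has no term $q=0$ because $\int w_a=0$. The first equalities in the other two lines are Gaussian integration by parts. Combining the three lines gives \eqref{eq:score} with the sum starting at $q=1$. That term vanishes, because $P_{a,1}=Q_{a,1}=\zeta_a$. Finally, $Q_{a,2}=0$ because $\int G=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
{\it Step 1: kernel estimates.} Let $\Pi_m=\sum_{|a|=m}w_a$, so that $K=\sum_{j\in\cI}2^{-j}\Pi_j/\tau_j$. Let $z_i$ be the position of the first nonzero digit of $x_i$, and let $z=z_1+\cdots+z_d$. For uniform $x$, we have $\Pb(z=q)\le q^{d-1}2^{-q}$.

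The univariate Walsh functions with last digit $k\ge1$ sum to $(-1)^{x_{i,k}}\prod_{l<k}\{1+(-1)^{x_{i,l}}\}$. This has modulus at most $2^k$ and vanishes unless $k\le z_i$. Counting the vectors $(k_i)$ with sum $j$ and $0\le k_i\le z_i$ gives
\begin{equation}\label{eq:Pi}
2^{-j}|\Pi_j(x)|\le\min\{(z-j+1)_+,\,j+1\}^{d-1}.
\end{equation}

Fix $m\in\cI$ and suppose that $z=m+t$ with $t\ge0$. For $j\le m$, use $z-j+1\le(t+1)(m-j+1)$. For $m<j\le z$, use $1/\tau_j\le2^{t/4}/\tau_m\le2^{t/4}\kappa_m$. Then \eqref{eq:Pi} gives
\[
|K|\le2(t+1)^d2^{t/4}\kappa_m .
\]
We also have $|K|\le1+t/100$. Under (a) this follows from $|K|\le\ell\le1$. Under (b), \eqref{eq:Pi} gives
\[
|K|\le\eta\min\{t+L^{1/4}+1,\,L+1\}^{d-1}
\le2^{d-1}\eta\big\{t(L+1)^{d-2}+(L^{1/4}+1)^{d-1}\big\}\le\frac t{100}+1,
\]
where we used $d\ge3$. Hence $e^{8|K|}\le C2^{t/8}$. Since $\Pi_m=0$ when $z<m$, we obtain for $p\in\{2,3\}$
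\begin{equation}\label{eq:Gamma}
\int|\Pi_m|\,|K|^pe^{8|K|}
\le C\kappa_m^p\sum_{t\ge0}(m+t)^{d-1}(t+1)^{4d}\,2^{-t+3t/4+t/8}
\le CL^{d-1}\kappa_m^p .
\end{equation}

{\it Step 2: comparison of $Y$ and $Y^-$.} Put $M=\int e^{G(x)-\ell/2}dx$. The shift identity gives $\E f(Y)^2=\E[Mf(Y^-)^2]$. By Jensen's inequality and $\int G=0$, we have $M\ge e^{-\ell/2}$.

We claim that $\E M^{-2}\le5$. This is immediate under (a). Under (b), $\ell\le L/100$, and $K$ vanishes unless $z\ge L-L^{1/4}$. Thus $\E M=1$ and
\[
\operatorname{Var}M=\int(e^K-1)\le e^\ell\,\Pb(z\ge L-L^{1/4})\le n^{-1/2}.
\]
Chebyshev's inequality now gives $\E M^{-2}\le4+e^\ell\,\Pb(M<1/2)\le5$.

Take $\beta\in\{0,1/2\}$ and write the right side of \eqref{eq:score} as $\E[A_af(Y^-)]$. By the Cauchy--Schwarz inequality,
\[
|\E[A_af(Y^-)]|\le\E[A_a^2/M]^{1/2}\|f(Y)\|_2\le C\|A_a\|_4\|f(Y)\|_2 .
\]
Given $Z$, the variable $F_a$ is a centered sum of independent terms, so $\E F_a^2\le n\ell$. Since $r_a$ is a square-integrable function of $Y$, taking the supremum over $f$ yields
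\begin{equation}\label{eq:rA}
\|r_a\|_2\le C\|A_a\|_4+\beta(n\ell)^{1/2}.
\end{equation}

{\it Step 3: moments of $A_a$.} The standard formulas for Wick products \citep{janson} give
\[
\E P_{a,q}^2=\frac1{q!}\int w_aK^q,\qquad
\E Q_{a,q}^2\le\frac{q\,\sigma_a^{-2}}{(q-1)!}\int K^{q-1}\le\frac{q^2}{q!}\int w_aK^q .
\]
The last inequality holds because all Walsh coefficients of $K$ are nonnegative, and its coefficient at $a$ is $\sigma_a^{-2}$.

The chaos expansion of $A_a$ starts at order $p=2$ if $\beta=0$, and at order $p=3$ if $\beta=1/2$. By Gaussian hypercontractivity, a chaos of order $q$ satisfies $\|\cdot\|_4\le3^{q/2}\|\cdot\|_2$. The triangle and Cauchy--Schwarz inequalities therefore give
\[
\|A_a\|_4^2\le Cn^2\sum_{q\ge p}\frac{4^qq^2}{q!}\int w_aK^q .
\]
Summing over layer $m$ and applying \eqref{eq:Gamma},
\[
\sum_{|a|=m}\|A_a\|_4^2\le Cn^2\int|\Pi_m|\,|K|^pe^{8|K|}\le Cn^2L^{d-1}\kappa_m^p .
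\]
With $\beta=0$, \eqref{eq:rA} gives $[r]_m^2\le CL^{d-1}s_m^2\kappa_m^2$. With $\beta=1/2$, it gives $[r]_m^2\le CL^{d-1}(s_m^2\kappa_m^3+s_m\ell)$.
\end{proof}

\section{Proof for Section~\ref{sec:lower}}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Round each coordinate of each observation up to a multiple of $n^{-2}$, and let $\hat\alpha_n$ be the resulting process. It takes at most $n^{2dn}$ values. Rounding changes each indicator on a set of $t$ of volume at most $d/n^2$, so $\|\alpha_n-\hat\alpha_n\|_{L^2}\le(d/n)^{1/2}$.

For $k\in\{1,2,\ldots\}^d$, the functions $e_k(t)=\prod_i\sqrt2\cos(2\pi k_it_i)$ are orthonormal. The functions
\[
g_k(x)=\int_{[x,1]}e_k=\prod_i\frac{-\sqrt2\sin(2\pi k_ix_i)}{2\pi k_i}
\]
are orthogonal and have mean zero. The covariances of the variables $\langle B,e_k\rangle$ are those of the variables $g_k(X_1)$. Hence the $\langle B,e_k\rangle$ are independent, with standard deviations $\prod_i(2\pi k_i)^{-1}$.

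At least $cR(\log R)^{d-1}$ indices satisfy $k_1\cdots k_d\le R$, as one sees by summing over $k_1,\ldots,k_{d-1}\le R^{1/d}$. Taking $R=Cn/L^{2-2}\cdot L^{2-d}=CnL^{2-d}$ with $C$ large, we can therefore select $N=\lceil2dn\log n\rceil$ such indices. Let $\xi$ be the vector of the corresponding standardized coefficients of $B$. It is standard normal in $\mathbb R^N$.

A ball of radius $e^{-3}\sqrt N$ in $\mathbb R^N$ has volume at most $(2\pi e^{-5})^{N/2}$, and hence Gaussian measure at most $e^{-5N/2}$. If
\[
\|\hat\alpha_n-B\|_{L^2}\le e^{-3}(2\pi)^{-d}\sqrt N/R,
\]
then $\xi$ lies in one of at most $n^{2dn}\le e^N$ fixed balls of this radius. This event has probability at most $e^{-n}$. Finally, $\sqrt N/R\ge cn^{-1/2}L^{d-3/2}$, which dominates the rounding error.
\end{proof}

\section{Proofs for Section~\ref{sec:coupling}}

We use three elementary bounds. First, $S_{\le m}$ has at most $2^{m+1}(m+1)^{d-1}$ coordinates, each with at most $n+1$ values. Its entropy therefore satisfies
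\begin{equation}\label{eq:entropy}
H(S_{\le m})\le C2^mL^d\qquad(m\le L).
\end{equation}
Next, direct calculation gives $\E(\tilde Y_a-S_a)^2\le\sigma_a^2$ and $\E(\tilde Y_a-\sqrt nZ_a)^2\le n^2/\sigma_a^2$. Hence
\begin{equation}\label{eq:ends}
[\tilde Y-S]_m^2\le(L+1)^{d-1}\tau_m,\qquad
[\tilde Y-\sqrt nZ]_m^2\le(L+1)^{d-1}s_m^2/\tau_m .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Condition on $D$. The density $p_u$ of $Y(u)$ satisfies $\partial_up=\frac12\sum_a(\sigma_a^2)'\partial_a^2p$. This is the continuity equation for the velocity field
\[
\dot y_a=-\tfrac12(\sigma_a^2)'\,\partial_a\log p_u(y).
\]
We have $\partial_a\log p_u(y)=(\E[V_a\mid Y=y,D]-y_a)/\sigma_a^2$. Since $V$ is bounded, this field is Lipschitz in $y$, uniformly in $u$. Its flow therefore carries $p_{u_0}$ to $p_u$, and we use the flow as the coupling. For $|a|=m$, along the flow,
\[
dY_a=-\tfrac12\,2^m\rho_a\,d\tau_m,\qquad
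d\tilde Y_a=-\tfrac12\,s_m^{1/2}(s_m+\tau_m)^{-3/2}\,r_a\,d\tau_m .
\]
Minkowski's inequality in each layer gives both bounds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fine}]
{\it Step 1: the noise schedule.} Put
\[
h=\lceil11d\log_2L\rceil,\qquad m_1=m_*-40dh,\qquad u_0=c_0^{-1}L^{d-2}(L-m_1+h),\qquad u_1=L^{10d}.
\]
Let $m_2$ be either $m_*$ or $\lfloor L\rfloor$, and let $\cJ=(m_1-h,m_2]$. This interval contains $O(\log L)$ layers. For $j\in\cJ$ and $u\in[u_0,u_1]$, set
\[
\tau_j(u)=\min\big\{u,\ u_0L^{(j-m_1)_+/(4h)}\big\}.
\]
The profile is nondecreasing in $j$ and satisfies condition (b) of Theorem~\ref{thm:bound}. Only layers $j>m_1$ change with $u$, and $\tau_j(u_1)=L^{10d}$ for $j\ge m_*$.

Let $D=S_{\le m_1-h}$. By \eqref{eq:ends}, passing from $S_{\le m_2}$ to $(D,\tilde Y_\cJ(u_0))$ costs at most
\begin{equation}\label{eq:initial}
\big\{|\cJ|(L+1)^{d-1}u_0\big\}^{1/2}\le CL^{d-3/2}\log L .
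\end{equation}
We then apply Lemma~\ref{lem:flow} conditionally on $D$. Write $r^D$ for the remainder \eqref{eq:r} in this conditional flow.

{\it Step 2: the effect of conditioning.} Fix $m\in\cJ$ with $m>m_1$. Put $\cI=(m-h,m_2]$ and $D'=S_{\le m-h}$. Let $\rho$ and $r$ refer to the unconditional law of $Y_\cI$. Let $\rho+\delta$ be the score of $Y_\cI$ given $D'$.

Each of these scores is a conditional expectation of $-\zeta$. The pair $(D,Y_{\cJ\setminus\cI})$ is a function of $D'$ and of noise that is independent of $(S,Z_\cI)$. So for $|a|=m$, the tower property gives
\[
r^D_a=\E\big[r_a+(n+\sigma_a^2)\delta_a\mid D,Y_\cJ\big].
\]
With $\gamma^2=\sum_{|a|=m}\E\delta_a^2$, Jensen's inequality yields
\begin{equation}\label{eq:split}
[r^D]_m\le[r]_m+(s_m+\tau_m)\gamma .
\end{equation}

De Bruijn's identity \citep{stam} states that the derivative of differential entropy in $\sigma_a^2$ is half the Fisher information in coordinate $a$. Apply it with and without conditioning on $D'$. Since $\E[\delta_a\mid Y_\cI]=0$, we get
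\[
\frac{d}{du}I(D';Y_\cI)=-\frac12\sum_{|a|\in\cI}(\sigma_a^2)'\,\E\delta_a^2 .
\]
Mutual information lies between $0$ and $H(D')$. Keeping only layer $m$ and using \eqref{eq:entropy},
\[
\int\gamma^2\,d\tau_m\le2^{1-m}H(D')\le C2^{-h}L^d\le C/u_1 .
\]
Hence $\int\gamma\,d\tau_m\le C$ by the Cauchy--Schwarz inequality.

{\it Step 3: the cost of the flow.} For $m-h<j\le m$, we have $\tau_j\ge L^{-1/4}\tau_m$. Thus $\kappa_m\le h^dL^{1/4}/\tau_m$ for the interval $\cI$. By \eqref{eq:flow2}, \eqref{eq:split} and Theorem~\ref{thm:bound}, layer $m$ moves by at most
\[
CL^{(d-1)/2}\int\kappa_m\,d\tau_m+\int\gamma\,d\tau_m\le CL^{d/2-1/4}(\log L)^{d+1}.
\]
The total over the $O(\log L)$ layers is at most $CL^{d/2}$. Let $\Xi$ be the vector $(D,\tilde Y_\cJ(u_1))$ for $m_2=\lfloor L\rfloor$. The vector for $m_2=m_*$ has the law of $\Xi_{\le m_*}$. Together with \eqref{eq:initial}, we have shown for both values of $m_2$ that
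\begin{equation}\label{eq:both}
\cW(S_{\le m_2},\Xi_{\le m_2})\le CL^{d-3/2}\log L .
\end{equation}

{\it Step 4: conclusion.} For $m_*<m\le L$, we have $s_m\le L^{5d}$ and $\tau_m(u_1)=L^{10d}$. By \eqref{eq:ends}, replacing these layers of $\Xi$ by $\sqrt nZ$ costs at most $CL^{d/2}$. The new layers are independent of $\Xi_{\le m_*}$. So we apply \eqref{eq:both} with $m_2=\lfloor L\rfloor$, make this replacement, and then apply \eqref{eq:both} with $m_2=m_*$ to return to $S_{\le m_*}$. The layers above $L$ can be coupled arbitrarily, at squared cost at most $4n\sum_{m>L}2^{-m}(m+1)^{d-1}\le CL^{d-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lattice}]
In this proof all vectors are restricted to the layers $1,\ldots,m_*$. Note that $s_{m_*}\ge L^{5d}$.

{\it Step 1: a short lattice basis.} We use hierarchical differences, as in the theory of sparse grids \citep{bg}. Identify an index $y$ with the point whose $i$th coordinate has digit one exactly at the positions in $y_i$. For $E\subset\{i:y_i\neq\emptyset\}$, let $y^E$ be obtained by deleting the largest element of $y_i$ for each $i\in E$. Define
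\[
b_y=\sum_E(-1)^{|E|}\phi(y^E).
\]
Coordinate $a$ of $b_y$ has modulus at most $2^d$. It vanishes unless $\max y_i\in a_i$ for every nonempty $y_i$. Therefore $b_y=0$ for $|y|>m_*$, and
\begin{equation}\label{eq:short}
\sum_a4^{-|a|}(b_y)_a^2\le8^d2^{-|y|}.
\end{equation}

The vector $\phi(x)$ depends only on the first $m_*$ digits of each coordinate of $x$. Telescoping in each coordinate writes $\phi(x)-\phi(0)$ as a sum of at most $(L+1)^d$ of the vectors $b_y$ with $1\le|y|\le m_*$. The differences $\phi(x)-\phi(0)$ span the whole space, because a Walsh polynomial with no constant term is constant only if it is zero. The number of these indices $y$ equals the dimension. Hence the $b_y$ form a basis, and $S-n\phi(0)$ lies in the lattice that they generate.

{\it Step 2: near invariance.} Let $p$ be the mass function of $S$, and let $S^+=S+\phi(X_{n+1})$. As in the entropy method of \citet{kv}, we bound the information carried by one summand. Independence and \eqref{eq:entropy} give
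\[
\iota:=I(X_{n+1};S^+)\le\frac{H(S^+)}{n+1}\le CL^{-4d}.
\]
Now $\iota$ is the average over $x$ of the relative entropy of $S+\phi(x)$ with respect to $S^+$. This relative entropy does not depend on $x$. Indeed, multiplying each coordinate $a$ by $w_a(x)$ preserves the laws of $S$ and $S^+$, and it sends $\phi(0)$ to $\phi(x)$.

Relative entropy bounds the squared Hellinger distance. Hence translation by any $\phi(x)-\phi(x')$ moves $\sqrt p$ by at most $2\sqrt\iota$ in $\ell^2$. Each basis vector is a sum of at most $2^{d-1}$ such differences, so
\begin{equation}\label{eq:hell}
\sum_v\big\{\sqrt{p(v+b_y)}-\sqrt{p(v)}\big\}^2\le4^d\iota .
\end{equation}

{\it Step 3: Fisher information.} Let $U=\sum_yu_yb_y$, where the $u_y$ are independent with density $\cos^2(\pi u/2)$ on $[-1,1]$. By \eqref{eq:short}, $\sum_m[U]_m^2\le CL^d$.

Consider a lattice edge in direction $b_y$, with endpoint masses $p_0$ and $p_1$. Along this edge, $S+u_yb_y$ has density $g(u)=p_0\cos^2(\pi u/2)+p_1\sin^2(\pi u/2)$, and
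\[
\int_0^1\frac{g'(u)^2}{g(u)}\,du\le\pi^2\frac{(p_1-p_0)^2}{p_0+p_1}\le2\pi^2(\sqrt{p_1}-\sqrt{p_0})^2 .
\]
Fisher information in a fixed direction is convex, so further independent summands cannot increase it. By \eqref{eq:hell}, for any noise profile, the score $\rho$ of $S+U+\sigma Z$ satisfies $\E\langle\rho,b_y\rangle^2\le C\iota$. The function $x\mapsto\langle\rho,\phi(x)\rangle$ has mean zero. Parseval's identity and the telescoping in Step 1 then give
\[
\E\sum_a\rho_a^2\le\E\int\langle\rho,\phi(x)-\phi(0)\rangle^2\,dx\le CL^{2d}\iota\le CL^{-2d}.
\]

{\it Step 4: conclusion.} Apply \eqref{eq:flow1} with $V=S+U$ and the constant profile $\tau_m=u$, for $u\in[\varepsilon,T]$. Sum over layers by Minkowski's inequality and let $\varepsilon\to0$. This gives
\[
\cW(S+U,\,Y^0+U)\le CTL^{-d}\le C .
\]
Removing $U$ from both sides costs $CL^{d/2}$. Finally,
\[
\sum_m[Y^0-\tilde Y^0]_m^2=\sum_a4^{-|a|}\big(\sqrt{n+\sigma_a^2}-\sqrt n\big)^2\le\sum_a\frac{T^2}n\le C .\qedhere
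\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coarse}]
For $u\ge0$ and $1\le j\le m_*$, put
\[
\theta_j=2^{3j/4}u,\qquad\tau_j=\max\{T,\ s_j\theta_j,\ s_j\theta_j^2\}.
\]
At $u=0$ this is the profile of $Y^0$. As $u\to\infty$, \eqref{eq:ends} shows that $\tilde Y\to\sqrt nZ$. As functions of $j$, the three terms in the maximum are proportional to $1$, $2^{-j/4}$ and $2^{j/2}$. Since also $\tau_j\ge T$, Theorem~\ref{thm:bound} applies under condition (a).

Fix $m$ and write $\theta=\theta_m$. For $j\le m$, we have $\tau_j\ge2^{(m-j)/4}s_m\theta$. For every $j$, we have $\tau_j\ge s_j\theta_j^{4/3}=s_m\theta^{4/3}$. These two inequalities give
\[
\kappa_m\le\frac C{s_m\theta},\qquad\ell\le\frac T{s_m\theta^{4/3}}.
\]
Layer $m$ does not move while $\theta\le T/s_m$. After that, $\tau_m=s_m\theta$ for $\theta\le1$, and $\tau_m=s_m\theta^2$ for $\theta\ge1$. By \eqref{eq:flow2} and Theorem~\ref{thm:bound}, its total displacement is at most
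\[
CL^{(d-1)/2}\Big[\int_{T/s_m}^1\min\big\{1,\ (s_m\theta)^{-1/2}+T^{1/2}\theta^{1/3}\big\}\frac{d\theta}\theta+\int_1^\infty\frac{d\theta}{\theta^3}\Big]
\le CL^{(d-1)/2}\log L .
\]
Summing the squares over at most $L$ layers completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Beck(1985)]{beck} J.~Beck. Lower bounds on the approximation of the multivariate empirical process. \emph{Z. Wahrsch. Verw. Gebiete}, 70:289--306, 1985.

\bibitem[Bonis(2020)]{bonis} T.~Bonis. Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields}, 178:827--860, 2020.

\bibitem[Bungartz and Griebel(2004)]{bg} H.-J. Bungartz and M.~Griebel. Sparse grids. \emph{Acta Numerica}, 13:147--269, 2004.

\bibitem[Cattaneo and Yu(2025)]{cy} M.~D. Cattaneo and R.~R. Yu. Strong approximations for empirical processes indexed by Lipschitz functions. \emph{Ann. Statist.}, 53, 2025.

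\bibitem[Cs\"org\H{o} and R\'ev\'esz(1975)]{cr} M.~Cs\"org\H{o} and P.~R\'ev\'esz. A new method to prove Strassen type laws of invariance principle II. \emph{Z. Wahrsch. Verw. Gebiete}, 31:261--269, 1975.

\bibitem[Dick and Pillichshammer(2010)]{dp} J.~Dick and F.~Pillichshammer. \emph{Digital Nets and Sequences}. Cambridge University Press, 2010.

\bibitem[Eldan et~al.(2020)]{emz} R.~Eldan, D.~Mikulincer, and A.~Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.}, 48:2494--2524, 2020.

\bibitem[Janson(1997)]{janson} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem[Kahane(1985)]{kahane} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec}, 9:105--150, 1985.

\bibitem[Kaimanovich and Vershik(1983)]{kv} V.~A. Kaimanovich and A.~M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11:457--490, 1983.

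\bibitem[Koml\'os et~al.(1975)]{kmt} J.~Koml\'os, P.~Major, and G.~Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. I. \emph{Z. Wahrsch. Verw. Gebiete}, 32:111--131, 1975.

\bibitem[Ledoux et~al.(2015)]{lnp} M.~Ledoux, I.~Nourdin, and G.~Peccati. Stein's method, logarithmic Sobolev and transport inequalities. \emph{Geom. Funct. Anal.}, 25:256--306, 2015.

\bibitem[Luschgy and Pag\`es(2004)]{lp} H.~Luschgy and G.~Pag\`es. Sharp asymptotics of the functional quantization problem for Gaussian processes. \emph{Ann. Probab.}, 32:1574--1599, 2004.

\bibitem[Massart(1989)]{massart} P.~Massart. Strong approximation for multivariate empirical and related processes, via KMT constructions. \emph{Ann. Probab.}, 17:266--291, 1989.

\bibitem[Otto and Villani(2000)]{ov} F.~Otto and C.~Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.}, 173:361--400, 2000.

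\bibitem[Rio(1994)]{rio94} E.~Rio. Local invariance principles and their application to density estimation. \emph{Probab. Theory Related Fields}, 98:21--45, 1994.

\bibitem[Rio(1996)]{rio96} E.~Rio. Vitesses de convergence dans le principe d'invariance faible pour la fonction de r\'epartition empirique multivari\'ee. \emph{C. R. Acad. Sci. Paris S\'er. I}, 322:169--172, 1996.

\bibitem[Stam(1959)]{stam} A.~J. Stam. Some inequalities satisfied by the quantities of information of Fisher and Shannon. \emph{Information and Control}, 2:101--112, 1959.

\bibitem[Tusn\'ady(1977)]{tusnady} G.~Tusn\'ady. A remark on the approximation of the sample DF in the multidimensional case. \emph{Period. Math. Hungar.}, 8:53--55, 1977.

\bibitem[Venkataramanan et~al.(2014)]{vjt} R.~Venkataramanan, A.~Joseph, and S.~Tatikonda. Lossy compression via sparse linear regression: performance under minimum-distance encoding. \emph{IEEE Trans. Inform. Theory}, 60:3254--3264, 2014.

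\bibitem[Walsh(1923)]{walsh} J.~L. Walsh. A closed set of normal orthogonal functions. \emph{Amer. J. Math.}, 45:5--24, 1923.

\bibitem[Zhai(2018)]{zhai} A.~Zhai. A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate. \emph{Probab. Theory Related Fields}, 170:821--845, 2018.

\end{thebibliography}
\end{document}
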